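# Punctured Gromov–Witten classes in terms of absolute Gromov–Witten classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnston expressed the punctured Gromov–Witten classes of a log modification of a simple normal crossings pair $(X,D)$ in terms of punctured classes of $(X,D)$. We remove the logarithmic terms from this reduction. After forgetting log structures, all these classes are finite graph sums of ordinary virtual classes of the strata of $X$, with tautological coefficients. The identity holds in the Chow group of stable maps, in every genus and for contact orders of any sign. In particular, the punctured theory of $(X,D)$ is determined by the absolute theory of its strata, which answers a question of Maulik and Ranganathan.

## 1. Introduction

We work over $\mathbb C$ with rational Chow groups. Let $X$ be a smooth projective variety and $D=D_1+\dots+D_k$ a simple normal crossings (snc) divisor. A *stratum* is a connected component of some $\bigcap_{i\in I}D_i$, including $X$ itself. A *type* $\tau$ is a realizable tropical type decorated by genera and curve classes. We write $\mathscr M(X,\tau)$ for the stack of $\tau$-marked stable punctured maps [ACGS].

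### 1.1. Previous results

Let $\widetilde X\to X$ be a log modification, $\gamma$ a lift of $\tau$, and $P$ a piecewise polynomial on the evaluation space. Johnston [J2, Theorem 1.1] proves
$$\mathrm{st}_*\big(\mathrm{ev}^*P\cap[\mathscr M(\widetilde X,\gamma)]^{\rm vir}\big)=\sum_{\tau'\to\tau}q_{\tau'}\cap[\mathscr M(X,\tau')]^{\rm vir},\tag{1.1}$$
where the $q_{\tau'}$ are polynomials in edge lengths and vertex positions. The punctured classes on the right remain unknowns.

Maulik and Ranganathan [MR, Theorem 8.1.1] reconstruct logarithmic Gromov–Witten cycles with *nonnegative* contact orders from the absolute cycles of the strata. This extends the case of a smooth divisor [MP]. Their result holds in $H^*(\overline M_{g,n})$, and in Chow when the strata have Chow–Künneth decompositions. They asked whether the punctured theory can also be reconstructed. Johnston lists this as a future direction [J2, §1.3].

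For one-vertex types mapping into a smooth divisor, the punctured class is a double ramification cycle with target [J2, Theorem 5.1], computed in [JPPZ]. Splitting theorems for a related theory with negative contact orders are proved in [HHS].

### 1.2. Results

A *strata graph* $\Phi$ is a connected graph with legs, together with:

- a genus $g_v$ and a class $\beta_v\in H_2(X)$ at each vertex $v$;
- a stratum $X_x$ for each vertex, edge or leg $x$, such that $X_x\subset X_v$ whenever $x$ is incident to $v$.

Let $h$ run over half-edges, including legs, and put
$$\overline M_\Phi=\prod_v\overline M_{g_v,n_v}(X_v,\beta_v)\ \times_{\prod_hX_{v(h)}}\prod_{x\text{ edge or leg}}X_x .\tag{1.2}$$
The class $[\overline M_\Phi]^{\rm vir}$ is the Gysin pullback of the product of the ordinary virtual classes.

A type $\tau$ has an underlying strata graph, and forgetting log structures gives a proper map $\rho:\mathscr M(X,\tau)\to\overline M_\tau$. A *degeneration* $\Phi\to\tau$ is an edge contraction, compatible with genera and classes, in which the stratum of each $x$ lies in the stratum of its image. It gives a finite map $\xi_\Phi:\overline M_\Phi\to\overline M_\tau$.

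Let $\mathcal L(X,\tau)$ be the idealized Artin fan of $\tau$-marked tropical maps. Its points are the types $\tau'\to\tau$. We keep only the finitely many that are stable, balanced and decorated by effective classes. A *tropical class* is an element in the image of the virtual pullback
$$A_*(\mathcal L(X,\tau))\to A_*(\mathscr M(X,\tau)).$$
Examples are the virtual class and its products with piecewise polynomials.

**Theorem A.** *For every type $\tau$ and every tropical class $c$ there is a finite expansion*
$$\rho_*c=\sum_{\Phi\to\tau}\xi_{\Phi*}\big(P_\Phi\cap[\overline M_\Phi]^{\rm vir}\big)\quad\text{in }A_*(\overline M_\tau),\tag{1.3}$$
*where $P_\Phi$ is a rational polynomial in the classes $\psi_h$, $\mathrm{ev}_h^*D_i$ and $\mathrm{ch}_j(R\pi_{v*}f^*\mathcal O(D_i))$.*

The expansion is pulled back from identities over the universal Picard stack that do not involve $X$ (Theorem 5.2).

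**Corollary B.** *In the situation of (1.1), let $P$ be any piecewise polynomial on the tropical moduli space of $\gamma$-marked maps, and let $a_l\geq0$. Then*
$$\rho_*\mathrm{st}_*\Big(P\prod_l\psi_l^{a_l}\cap[\mathscr M(\widetilde X,\gamma)]^{\rm vir}\Big)$$
*has an expansion (1.3) in absolute classes of the strata of $X$.*

**Corollary C.** *All punctured descendant invariants of $(X,D)$, with arbitrary insertions from $H^*(X_l)$, are determined by the absolute descendant invariants of the strata and their classical topology: their cohomology rings, the maps induced by inclusions, and the classes $D_i$. If the descendant Gromov–Witten classes of all strata are tautological in $H^*(\overline M_{g,n})$, so are the punctured classes.*

Corollary B replaces the right side of (1.1) by absolute classes, and allows descendants and more general $P$. Compared with [MR], Theorem A covers negative contact orders and all tropical types. It also holds in Chow, on the space of maps, with no Künneth hypothesis.

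The scope differs from (1.1) in two ways. Our identity holds after applying $\rho_*$, since the absolute classes live on $\overline M_\tau$. We also treat snc pairs over a point, while (1.1) allows log smooth families. The coefficients $P_\Phi$ come from a finite recursion, and we do not claim a closed formula.

### 1.3. Method and conventions

We start from the stack of line bundles with sections on nodal curves. We modify the sheaves along the subcurves where the sections vanish, until the sections vanish nowhere. The result is a subdivision of the stack of log maps to $[\mathbb A^1/\mathbb G_m]^k$. Each step is a $\mathbb G_m$ wall-crossing whose correction term has a controlled form.

The modifications are modelled on Langton's algorithm [La], and the wall-crossing uses a master space as in Thaddeus [Th]. The twisted sheaves are those familiar from compactified Jacobians and [HMPPS]. Related ideas appear in Gathmann's recursion [Ga] and in the Brill–Noether wall-crossing of Abreu and Pagani [AP]. The proof of Theorem A uses neither (1.1), a degeneration formula, nor a formula for double ramification cycles.

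We use Kresch's Chow groups [Kr], proper pushforward along morphisms of Deligne–Mumford (DM) type [BS, Appendix B], and virtual pullback [Ma]. We identify Artin fans with cone stacks [CCUW], and they are all of finite type.

## 2. Twists and cuts

### 2.1. The universal base

Fix $g,n,k,d,b$. Let $\mathfrak B$ be the stack of tuples $(C,p_1,\dots,p_n,H,L_1,\dots,L_k)$, where:

- $(C,p_1,\dots,p_n)$ is prestable of genus $g$;
- $H$ is an ample line bundle of degree $d$;
- each line bundle $L_i$ has total degree $0$, and degree at most $b$ on every subcurve.

This stack is smooth and of finite type. It is a quotient stack, since for $N\gg0$ the frame bundle of $\pi_*(H^N\oplus H^{N+1}\oplus\bigoplus_i L_i\otimes H^N)$ has trivial stabilizers.

From now on, graphs are decorated by genera and multidegrees. Let $\mathcal A$ be the Artin fan of the cone stack of metric dual graphs of $\mathfrak B$. As in [CCUW], the map $\mathfrak B\to\mathcal A$ is strict, smooth and surjective.

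Let $\mathcal A_\Gamma\to\mathcal A$ be the finite unramified map parametrizing contractions of the dual graph onto $\Gamma$. For $\mathcal W\to\mathcal A$ put
$$\mathfrak B_{\mathcal W}=\mathfrak B\times_{\mathcal A}\mathcal W,\qquad \mathcal W_\Gamma=\mathcal W\times_{\mathcal A}\mathcal A_\Gamma .$$
Thus $\mathfrak B_\Gamma$ parametrizes curves glued from pieces $C_v$ according to $\Gamma$. For $Z\subset V(\Gamma)$, let $C_Z$ be the union of the corresponding pieces.

Let $\mathsf R_\Gamma$ be the ring of classes on $\mathfrak B_\Gamma$ generated by
$$\psi_h,\qquad p_h^*c_1(L_i),\qquad \mathrm{ch}_j(R\pi_{v*}L_i).$$
The normalization sequence shows that these rings are compatible with pullback along contractions. Together with the sequences for twisting at a section, it also shows that $\mathsf R_\Gamma$ contains the Chern classes of
$$R\pi_*\Big(L_i|_{C_Z}\big(\textstyle\sum_h n_hp_h\big)\Big),\tag{2.1}$$
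where $n_h\in\mathbb Z$ and the $p_h$ are smooth points of $C_Z$.

Let $G$ be a coherent sheaf on the universal curve over $\mathfrak B_{\mathcal W}$, flat over the base. Using $H$, represent $R\pi_*G$ by a complex of vector bundles $[E^0\to E^1]$. The stack $\mathbb V(G)$ of sections of $G$ is the zero locus of the differential in the total space of $E^0$. Flat pullback followed by the localized Euler class of $E^1$ gives the virtual pullback
$$\nu_G^!:A_*(\mathcal W)\to A_*(\mathbb V(G)).$$
It commutes with proper pushforward, flat pullback and Gysin maps. We use the same symbol after restricting to an open substack.

If $G_1\subset G_2$ has flat quotient with support finite over the base, the inclusion $\iota:\mathbb V(G_1)\to\mathbb V(G_2)$ satisfies
$$\iota_*\nu^!_{G_1}a=e\big(\pi_*(G_2/G_1)\big)\cap\nu^!_{G_2}a.\tag{2.2}$$

### 2.2. Twists

Let $\mathcal T\to\mathcal A$ be a morphism of Artin fans. For a cone $\sigma$ of $\mathcal T$, let $\sigma^\vee$ be its monoid of nonnegative integral linear functions. Write $q\le q'$ if $q'-q\in\sigma^\vee$, and $q<q'$ if also $q\ne q'$. An element $q\in\sigma^\vee$ gives a line bundle $\mathcal O(q)$ with a section $\chi^q$. The cone carries a graph with edge lengths $\ell_h>0$.

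A *twist* $\alpha$ assigns an element $\alpha(v)\in\sigma^\vee$ to each vertex, compatibly with face maps, subject to the following condition. For each oriented edge $h$ from $v$ to $v'$, the difference $\Delta_h\alpha=\alpha(v')-\alpha(v)$ lies between two consecutive integer multiples of $\ell_h$.

Let $m=m_h(\alpha)$ be the least integer with $\Delta_h\alpha<m\ell_h$, and put
$$u_h=m\ell_h-\Delta_h\alpha>0,\qquad w_h=\ell_h-u_h\ge0 .$$

A twist defines a monomial ideal $I_\alpha$ on the universal curve over $\mathfrak B_{\mathcal T}$. At smooth points of the component $v$ it is generated by $\chi^{\alpha(v)}$. At a node $xy=\chi^{\ell_h}$, with $y$ the coordinate on the branch $v$, it is generated by the monomials $\chi^qy^j$ ($j\in\mathbb Z$) such that
$$q\ge\alpha(v),\qquad q+j\ell_h\ge\alpha(v').$$
Hence $\alpha\le\alpha'$ implies $I_{\alpha'}\subset I_\alpha$.

Separating the cases $j\ge m$ and $j<m$ gives two generators at the node:
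$$\eta_1=\chi^{\alpha(v)}y^m,\qquad \eta_2=\chi^{\alpha(v')}x^{1-m},\qquad x\eta_1=\chi^{u_h}\eta_2,\qquad y\eta_2=\chi^{w_h}\eta_1 .$$
In this étale local model, $I_\alpha$ is free over the base with basis
$$y^j\eta_1,\quad x^j\eta_2\qquad(j\ge0).\tag{2.3}$$
So $I_\alpha$ is flat, has torsion-free fibres of rank one, and commutes with base change of Artin fans. It is invertible where $\alpha$ has integer slopes.

### 2.3. Cuts

Fix $L=L_i$ and put $F=L\otimes I_\alpha$. For a set of vertices $Z$, let $\partial Z$ be the set of edges oriented from the complement $Z^c$ to $Z$.

A *cut* is a pair $\kappa=(Z,m)$ with $m:\partial Z\to\mathbb Z$. Its *weight* is
$$\theta(\kappa)=\Big(\deg H|_{C_Z},\ -\sum_{h\in\partial Z}m_h\Big)\in\mathbb Z^2,$$
ordered lexicographically. Cuts pull back along contractions, preserving the weight.

A cut is *admissible* at a point if $m_h\ge m_h(\alpha)$ for all $h\in\partial Z$. For a cut of $\Gamma$ this is a closed condition on $\mathcal T_\Gamma$, given by the equations $\chi^{\max(m_h\ell_h-\Delta_h\alpha,\,0)}=0$.

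Over the admissible locus, define $F(\kappa)\subset F$ as follows. It equals $F$ off $C_Z$, is zero off $C_{Z^c}$, and is generated by $\chi^{\alpha(v)}y^{m_h}$ at the node $h\in\partial Z$. At such a node it is spanned by part of the basis (2.3). So both $F(\kappa)$ and $F/F(\kappa)$ are flat.

For a section $s$ of $F$ on a geometric fibre, let $Z(s)$ be the set of components on which $s$ vanishes generically. Put
$$\kappa(s)=\big(Z(s),(m_h(\alpha))_h\big),\qquad \theta(s)=\theta(\kappa(s)).$$

**Lemma 2.1.**

1. *The section $s$ lies in $F(\kappa(s))$. If $\kappa=(Z,m)$ is admissible and $Z\subset Z(s)$, then $\theta(\kappa)\le\theta(s)$, with equality only for $\kappa=\kappa(s)$.*
2. *We have $\sum_{h\in\partial Z(s)}m_h(\alpha)\le b$.*
3. *If $Z(s)=\emptyset$, then $\alpha$ has integer slopes and $s$ vanishes nowhere.*

*Proof.* (1) At a node of $\partial Z(s)$, restriction to the branch $x\ne0$ kills exactly the span of the $y^j\eta_1$. This gives the first claim. The second follows from the ampleness of $H$ and the definition of admissibility.

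(2) Let $n_h$ be the least integer with $\Delta_h\alpha\le n_h\ell_h$, and let $\bar h$ be the reverse of $h$. Then $n_h+n_{\bar h}$ is $0$ if the slope is an integer, and $1$ otherwise.

On the normalization of a component, $F$ modulo torsion is isomorphic to $L(-\sum n_hp_h)$, with the sum over outgoing edges. For $v\notin Z(s)$, the section $s$ gives a nonzero section of this bundle. By (1), it still does so after replacing $n_h$ by $m_h(\alpha)$ for $h\in\partial Z(s)$. Summing degrees gives
$$\sum_{h\in\partial Z(s)}m_h(\alpha)+\sum_{\text{edges within }Z(s)^c}(n_h+n_{\bar h})\le\deg L|_{C_{Z(s)^c}}\le b .$$

(3) If $Z(s)=\emptyset$, the middle term is $0$. So all slopes are integers and $F$ has degree $0$ on each component. Hence $s$ has no zeros. ∎

## 3. Elementary modifications

Let $\mathfrak S=\mathbb V(\bigoplus_iL_i)$ over $\mathfrak B$. A *stage* consists of an Artin fan $\mathcal T\to\mathcal A$, twists $\alpha_1,\dots,\alpha_k$, and an open substack
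$$U\subset\mathbb V\Big(\bigoplus_i F_i\Big),\qquad F_i=L_i\otimes I_{\alpha_i},$$
with two properties:

- **(S1)** The map $U\to\mathfrak S$ induced by $F_i\to L_i$ is proper and of DM type.
- **(S2)** At every point of $U$, the twist $\alpha_i$ is constant on $Z(s_i)$.

The initial stage is $(\mathcal A,0,\mathfrak S)$.

Suppose that $Z(s_i)\ne\emptyset$ somewhere on $U$. We construct a new stage by modifying the $i$-th sheaf only, and we drop the index $i$. Let $\theta$ be the largest value of $\theta(s)$ on $U$.

**The centre.** Let $\overline{\mathcal Y}\to\mathcal T$ be the stack of admissible cuts of weight $\theta$. It is a disjoint union of closed substacks of the stacks $[\mathcal T_\Gamma/\mathrm{Aut}(\Gamma,\kappa)]$, where all edges of $\Gamma$ lie in $\partial Z$. The union is finite, because the $m_h$ are bounded below and have fixed sum. So $\overline{\mathcal Y}\to\mathcal T$ is finite and unramified.

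Let $\mathcal Y\subset\overline{\mathcal Y}$ be the open substack where $m_h=m_h(\alpha)$ for all $h\in\partial Z$ and $\alpha$ is constant on $Z$. Locally it is the zero locus of the $\chi^{u_h}$, $h\in\partial Z$.

Let $Y\subset U\times_{\mathcal T}\overline{\mathcal Y}$ be the closed substack where $s$ lies in $F(\kappa)$. By Lemma 2.1(1) and the maximality of $\theta$, we have $\kappa=\kappa(s)$ on $Y$. By (S2), $Y$ therefore lies over $\mathcal Y$. The map $Y\to U$ is finite, unramified and injective on geometric points. So it is a closed immersion, with image $\{\theta(s)=\theta\}$.

**The new fan.** For each point $(\sigma,\kappa)$ of $\mathcal Y$, consider the cone
$$\sigma_\kappa=\{(r,t)\in\sigma\times\mathbb R_{\ge0}:\ t\le u_h(r)\text{ for all }h\in\partial Z\}.$$
A face on which $t\not\equiv0$ lies over a face $\sigma'\subset\sigma$ on which no $u_h$ vanishes identically. Then $(\sigma',\kappa)$ is again a point of $\mathcal Y$. So these cones glue to each other, and to $\mathcal T$ along $t=0$, to form an Artin fan $\mathcal T'\to\mathcal T$.

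Write $\mathsf t=\chi^t$ and $u'_h=u_h-t$. The open substack $\{\mathsf t\ne0\}$ is $\mathcal T$, and the divisor $\{\mathsf t=0\}$ maps to $\mathcal Y$. Up to nilpotents, the locus where $\mathsf t$ and all $\chi^{u_h'}$ vanish is $\mathcal Y\times B\mathbb G_m$.

**The new sheaf.** Put $\alpha'=\alpha+t\,1_Z$. This is a twist because $0\le t\le u_h$. Let $F'=L\otimes I_{\alpha'}$. At a node of $\partial Z$ its generators are $\eta_1$ and $\mathsf t\eta_2$. With $Q=F/F(\kappa)$, the basis (2.3) gives an exact sequence
$$0\to F'\to F\to Q|_{\{\mathsf t=0\}}\to0.\tag{3.1}$$

Over $\mathcal Y\times B\mathbb G_m$, the two generators are killed by $x$ and by $y$ respectively. Hence
$$F'=F(\kappa)\oplus\Big(L|_{C_Z}\big(\textstyle\sum_{h\in\partial Z}(m_h-1)p_{\bar h}\big)\otimes\mathcal O(-\alpha(Z)-t)\Big)\tag{3.2}$$
there, where $\alpha(Z)$ is the constant value of $\alpha$ on $Z$. The first summand is $\mathbb G_m$-fixed. The second has nonzero weight and maps to zero in $F$.

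Put $F'_j=F_j$ for $j\ne i$. Let $\mathfrak D\subset\mathbb V(\bigoplus_jF'_j)$ be the preimage of $U$, and let
$$U'=\{\theta(s')<\theta\}\subset\mathfrak D .$$

**Proposition 3.1.** *There is a finitely generated graded $\mathcal O_U$-algebra $R$ such that*
$$\mathfrak D=[\operatorname{Spec}_UR/\mathbb G_m],\qquad R_{\le0}=\mathcal O_U[\mathsf t],\qquad\deg\mathsf t=-1,$$
*and $U'$ is the complement of $V(R_{>0})$. Moreover $(\mathcal T',\alpha',U')$ is a stage.*

*Proof.* We describe, locally on $U$, the $\mathbb G_m$-torsor over $\mathfrak D$ associated with $\mathcal O(t)$.

A point of $\mathfrak D$ with $\mathsf t=0$ determines a cut $\kappa$, and by (3.1) its image satisfies $(s,\kappa)\in Y$. So $\mathfrak D\to U$ is an isomorphism away from $Y$, and there $R=\mathcal O_U[\mathsf t^{\pm1}]$.

Now work near a point of $Y$, over a smooth chart $\operatorname{Spec}A\to\mathfrak B_{\mathcal T}$ with cone $\sigma$. Since $Y\to U$ is an embedding, only one cut $\kappa$ occurs nearby. We may therefore replace $\mathfrak B_{\mathcal T'}$ by $[\operatorname{Spec}A'/\mathbb G_m]$, where
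$$A'=A\otimes_{\mathbb C[\sigma^\vee]}\mathbb C[\sigma_\kappa^\vee].$$
The monoid $\sigma_\kappa^\vee$ is the saturation of the monoid generated by $\sigma^\vee$, $t$ and the $u'_h$. Hence $A'_{\le0}=A[\mathsf t]$, and $V(A'_{>0})$ is set-theoretically the zero locus of the $\chi^{u'_h}$.

Represent $R\pi_*(\bigoplus_jF_j)\to R\pi_*Q$ by a termwise surjection $E^\bullet\to\bar E^\bullet$. Here the complexes lie in degrees $0,1$ and are free over $A$ and $A/(\chi^{u_h})_h$ respectively. By (3.1), $R\pi_*(\bigoplus_jF'_j)$ is represented by the kernel of
$$E^\bullet\otimes A'\to\bar E^\bullet\otimes A'/(\mathsf t).$$
Choose coordinates $(\mathbf a,\mathbf b)$ on $E^0$ in which the map to $\bar E^0$ is $\mathbf b$. The degree $0$ term of the kernel complex then has coordinates $(\mathbf a,\mathbf b')$, with $\mathbf b=\mathsf t\mathbf b'$ and $\deg\mathbf b'=1$.

So, locally on $U$, the torsor is the spectrum of a graded quotient $R$ of $A'[\mathbf a,\mathbf b']$. The nonpositive part of the latter ring is $A[\mathbf a,\mathbf b][\mathsf t]$. Thus $\mathcal O_U[\mathsf t]\to R_{\le0}$ is surjective. It is injective because $R[\mathsf t^{-1}]=\mathcal O_U[\mathsf t^{\pm1}]$.

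The set $V(R_{>0})$ is given by $\chi^{u'_h}=0$ for all $h$ and $\mathbf b'=0$. Where $\mathsf t\ne0$, this is $Y=\{\theta(s')=\theta\}$. Where $\mathsf t=0$, it is the fixed locus. By (3.2), this is the locus where all $\chi^{u'_h}$ vanish and $Z\subset Z(s')$.

On the other hand, where $\mathsf t=0$ we have $Z(s')\subset Z(s)=Z$, because $F'=F$ off $C_Z$. Also $m_h(\alpha')$ equals $m_h$ if $\chi^{u'_h}=0$, and $m_h+1$ otherwise. Therefore $\theta(s')\le\theta$ on $\mathfrak D$, with equality exactly on $V(R_{>0})$.

It follows that $U'$ is the stack-theoretic Proj of $R_{\ge0}$. It is proper and of DM type over $U$, which gives (S1). The inclusion $Z(s')\subset Z$ gives (S2). ∎

Apply this construction repeatedly with $i=1$. The maximal weight decreases strictly. By Lemma 2.1(2), it stays in the well-ordered set $\{1,\dots,d\}\times\mathbb Z_{\ge-b}$ as long as $Z(s_1)\neq\emptyset$ somewhere. So after finitely many steps $Z(s_1)$ is empty everywhere. Then treat $i=2,\dots,k$ in turn; these steps do not change the earlier sections. We obtain stages
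$$(\mathcal T_j,\alpha^{(j)},U_j),\qquad 0\le j\le N,$$
with $U_0=\mathfrak S$ and $Z(s_i)=\emptyset$ on $U_N$ for all $i$.

## 4. Wall-crossing

Since $\mathfrak B$ is a quotient stack, Chow identities of a fixed degree can be checked after base change to an approximation $B\to\mathfrak B$ by an algebraic space [EG]. In this section we may therefore treat $U$ as a DM stack.

Put $\delta=c_1(\mathcal O(t))$. The localization theorem [Kr, Theorem 5.3.5] says that, for a $\mathbb G_m$-action on a DM stack, pushforward from the fixed locus is an isomorphism after inverting the equivariant parameter. Its inverse gives a map
$$\mathrm{loc}:A_*(\mathfrak D)\to A_*(Y)[\delta^{\pm1}].$$

**Lemma 4.1.** *Let $p:U'\to U$ and $\iota:Y\to U$ be the natural maps. For $c\in A_*(\mathfrak D)$,*
$$p_*(c|_{U'})=c|_U-\iota_*\operatorname{Res}_{\delta}\mathrm{loc}(c),$$
*where $\operatorname{Res}_\delta$ takes the coefficient of $\delta^{-1}$. The same holds after any finite base change of $U$.*

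*Proof.* We use only the description by $R$, which is stable under base change. Adjoin a variable $z$ of degree $1$ and put
$$M=\big[(\operatorname{Spec}R[z]\setminus V(R_{>0},z))/\mathbb G_m\big].$$
This stack is proper over $\operatorname{Spec}R[z]_0=U\times\mathbb A^1$, where $\mathbb A^1$ has coordinate $\mathsf tz$. Let a second $\mathbb G_m$ scale $z$, and let $\lambda$ be the equivariant class of $0\in\mathbb A^1$.

There are two fixed loci. One is $Y$, inside $\{z\ne0\}=\operatorname{Spec}R$, where $\lambda=\delta$. The other is the Cartier divisor $\{z=0\}=U'$, with normal class $\lambda-\delta$.

Pull $c$ back along the flat map $[M/\mathbb G_m]\to\mathfrak D$, and push it forward equivariantly to $U\times\mathbb A^1$. The result is a polynomial $f(\lambda)\in A_*(U)[\lambda]$. Restricting to $\mathsf tz\neq0$ shows that $f(0)=c|_U$. Localization on $M$ gives
$$\frac{f(\lambda)}\lambda=\iota_*\mathrm{loc}(c)|_{\delta=\lambda}+p_*\frac{c|_{U'}}{\lambda-\delta}.$$
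Take the coefficient of $\lambda^{-1}$. ∎

**Example.** Take $k=1$ and restrict to smooth curves. There is one step, centred at the zero section $Y=\mathfrak B$. For $c=\nu^![\{\mathsf t=0\}]$ we have
$$\mathrm{loc}(c)=\sum_jc_j(-R\pi_*L)(-\delta)^{g-1-j}.$$
The lemma gives $\iota_*c_g(-R\pi_*L)$, in agreement with the classical formula for the locus $L\cong\mathcal O$.

We now define a family of classes that is preserved by wall-crossing. Fix a graph $\Gamma_0$ and subsets $Z_1^0,\dots,Z_k^0\subset V(\Gamma_0)$. With $\mathcal I$ denoting ideal sheaves, put
$$\mathfrak S_0=\mathbb V\Big(\bigoplus_iL_i\otimes\mathcal I_{C_{Z_i^0}}\Big)\quad\text{over }\mathfrak B_{\Gamma_0}.$$
This stack is finite over $\mathfrak S$.

A *frame* $\Lambda$ is a contraction $\Gamma\to\Gamma_0$ together with cuts $\kappa_i=(Z_i,m_i)$ of $\Gamma$, for $1\le i\le k$. Given a stage, let $\mathcal T_\Lambda\subset\mathcal T_\Gamma$ be the reduced closed substack where, for each $i$:

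- **(a)** $\kappa_i$ is admissible for $\alpha_i$;
- **(b)** $\alpha_i(v)>0$ for each vertex $v$ lying over $Z_i^0$ but not over $Z_i$.

Let $G_\Lambda=\bigoplus_iF_i(\kappa_i)$ over $\mathcal T_\Lambda$. Let $U_\Lambda\subset\mathbb V(G_\Lambda)$ be the preimage of $U$, which is finite over $U$.

By (b), the map $F_i(\kappa_i)\to L_i$ vanishes on $C_{Z_i^0}$. This gives a map $\mathbb V(G_\Lambda)\to\mathfrak S_0$. Its restriction $\rho_\Lambda:U_\Lambda\to\mathfrak S_0$ is proper by (S1). Define
$$\mathsf T(U)=\operatorname{span}\big\{\rho_{\Lambda*}(P\cap\nu^!_{G_\Lambda}a)\ :\ \Lambda\text{ a frame},\ P\in\mathsf R_\Gamma,\ a\in A_*(\mathcal T_\Lambda)\big\}\subset A_*(\mathfrak S_0).$$

**Proposition 4.2.** *For the modification of Section 3, $\mathsf T(U')\subset\mathsf T(U)$.*

*Proof.* Take a generator of $\mathsf T(U')$, given by $\Lambda$, $P$ and $a\in A_*(\mathcal T'_\Lambda)$. Write $G'_\Lambda=\bigoplus_jF'_j(\kappa_j)$, and let $\mathfrak D_\Lambda\subset\mathbb V(G'_\Lambda)$ be the preimage of $\mathfrak D$. The class $c=P\cap\nu^!a$ is defined on all of $\mathfrak D_\Lambda$.

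Push $c$ forward along the finite map $\mathfrak D_\Lambda\to\mathfrak D\times_{\mathfrak S}\mathfrak S_0$ and apply Lemma 4.1. The term $c|_U$ gives the generator of $\mathsf T(U)$ associated with $(\Lambda,P,a|_{\mathcal T_\Lambda})$. It remains to treat the residue.

*Step 1: the fixed locus in the fan.* Consider the reduced locus in $\mathcal T'_\Lambda$ where $\mathsf t$ and all $\chi^{u'_h}$ vanish. It has the form $\mathcal W\times B\mathbb G_m$, with $\mathcal W$ closed in $\mathcal Y_\Gamma$. Intersect $a$ first with $\mathsf t=0$, and then with the zero locus of the section $(\chi^{u'_h})_h$ of $\bigoplus_h\mathcal O(u'_h)$. This gives a class $a_0\in A_*(\mathcal W)[\delta]$.

On $\mathcal W$, contract all edges of the dual graph except those of $\Gamma$ and of $\partial Z$. The resulting graph is locally constant. Pass to a finite étale cover, divide by its degree, and work on one connected component. We may then assume that this graph is a fixed $\Gamma'\to\Gamma$, that $\kappa=(Z,m)$ is a cut of $\Gamma'$, and that $\mathcal W$ is locally closed in $\mathcal T_{\Gamma'}$.

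*Step 2: the fixed and moving sheaves.* Let $i$ be the index being modified. At a node of $\partial Z$, the subsheaf $F'(\kappa_i)$ is zero, is all of $F'$, or is supported on one branch. So it is compatible with the decomposition (3.2), and $G'_\Lambda=G^{\rm fix}\oplus G^{\rm mov}$.

The fixed part is $G_{\Lambda'}$ for the following frame on $\Gamma'$. The cuts $\kappa_j$ with $j\ne i$ are pulled back from $\Gamma$. The $i$-th cut has vertex set $Z_i\cup Z$. Its multiplicity is $m_{i,h}$ on edges entering $Z_i$, and $m_h$ on edges entering $Z\setminus Z_i$.

We have $\alpha'=\alpha$ outside $Z$, and $\alpha'\ge\alpha$ everywhere. So conditions (a) and (b) for $(\Lambda,\alpha')$, together with the admissibility of $\kappa$, imply (a) and (b) for $(\Lambda',\alpha)$. Thus $\mathcal W\subset\mathcal T_{\Lambda'}$.

The moving part is supported on $C_{Z\setminus Z_i}$, where $\alpha'$ is constant. At each boundary node it is generated by $\chi^{\alpha(Z)+t}$ times a power of the local coordinate. Hence, for some integers $n_h$,
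$$G^{\rm mov}=L_i|_{C_{Z\setminus Z_i}}\big(\textstyle\sum_h n_hp_h\big)\otimes\mathcal O(-\alpha(Z)-t).\tag{4.1}$$

*Step 3: the residue.* The class $\mathrm{loc}(c)$ is the pushforward, from the part of $U_{\Lambda'}$ lying over $\mathcal W$, of
$$\frac{P\cap\nu^!_{G_{\Lambda'}}a_0}{\delta\cdot\prod_{h\in\partial Z}\big(c_1(\mathcal O(u_h))-\delta\big)\cdot e(R\pi_*G^{\rm mov})}.\tag{4.2}$$
The first two factors of the denominator come from the self-intersection formula for the two intersections defining $a_0$. For the third, represent $R\pi_*G^{\rm mov}$ by $[E^0\to E^1]$, with both terms of nonzero weight. Pushing forward to $E^0$ and restricting to the zero section shows that the virtual pullback localizes to multiplication by $e(E^1)/e(E^0)$.

Expand (4.2) in $\delta^{-1}$. By (2.1) and (4.1), the coefficients of the inverse denominator are polynomials in $\mathsf R_{\Gamma'}$, the $c_1(\mathcal O(u_h))$, and $c_1(\mathcal O(\alpha(Z)))$. The last two kinds of classes come from $\mathcal W$ and can be absorbed into $a_0$. So the residue is a finite sum of terms
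$$P'\cap\nu^!_{G_{\Lambda'}}a',\qquad P'\in\mathsf R_{\Gamma'},\quad a'\in A_*(\mathcal W).$$

*Step 4: passing to the closure.* By excision, extend $a'$ to the closure $\overline{\mathcal W}\subset\mathcal T_{\Lambda'}$. We claim that no point of $U_{\Lambda'}$ lies over $\overline{\mathcal W}\setminus\mathcal W$.

At a point over $\overline{\mathcal W}$, the cut $\kappa$ is admissible and $Z\subset Z(s_i)$. By Lemma 2.1(1) and the maximality of $\theta$, we get $\kappa=\kappa(s_i)$. By (S2), the point lies over $\mathcal Y$. Since $\mathcal W$ is closed in the preimage of $\mathcal Y$, the point lies over $\mathcal W$. This proves the claim.

So extending $a'$ does not change the class, and each term pushes forward to a generator of $\mathsf T(U)$. ∎

## 5. The universal identity

Let $\mathcal L\to\mathcal A$ be the Artin fan of $k$-tuples of twists $\varphi_i$ with integer slopes that are balanced: the outgoing slopes of $\varphi_i$ at $v$ sum to $\deg L_i|_{C_v}$. Summing over a sublevel set of $\varphi_i$ bounds every slope by $b$, so $\mathcal L$ is of finite type.

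Let $\mathfrak N\subset\mathbb V(\bigoplus_iL_i\otimes I_{\varphi_i})$ be the open substack where all the sections vanish nowhere. These sections identify $L_i$ with $I_{\varphi_i}^{-1}$. So $\mathfrak N$ is the stack of tuples $(C,p_1,\dots,p_n,H,\varphi)$, and it is smooth and surjective over $\mathcal L$.

The stack $\mathfrak N$ has the expected dimension $\dim\mathfrak B+k(1-g)$. Its defining section is therefore regular relative to $\mathcal L$. So on $\mathfrak N$ the map $\nu^!$ is flat pullback, and this remains true after any base change of $\mathcal L$.

**Proposition 5.1.** *There is an open substack $\widetilde{\mathcal L}\subset\mathcal T_N$ on which $\alpha^{(N)}$ defines a subdivision $\widetilde{\mathcal L}\to\mathcal L$, and $U_N=\mathfrak N\times_{\mathcal L}\widetilde{\mathcal L}$.*

*Proof.* By Lemma 2.1(3), on $U_N$ the tuple $\varphi=\alpha^{(N)}$ lies in $\mathcal L$ and the sections vanish nowhere.

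For a nowhere vanishing section, its image in $L_i\otimes I_{\alpha_i^{(j)}}$ vanishes exactly on the components with $\alpha_i^{(j)}(v)\ne\varphi_i(v)$. So the weight inequalities defining $U_1,\dots,U_N$ depend only on the point of $\mathcal T_N$. Since $\mathfrak N\to\mathcal L$ is smooth and surjective, it follows that $U_N=\mathfrak N\times_{\mathcal L}\widetilde{\mathcal L}$ for an open $\widetilde{\mathcal L}\subset\mathcal T_N$.

Both cone stacks are finite, so it suffices to show that every integral point $\varphi$ of $\mathcal L$ lifts uniquely to $\widetilde{\mathcal L}$. Choose a point of $\mathfrak N$ over the corresponding standard log point. We show by induction on $j$ that there is a unique integral point of $\mathcal T_j$ over the given metric graph such that $\alpha^{(j)}\le\varphi$ and the induced sections lie in $U_j$. This is clear for $j=0$.

Consider one step, in the notation of Section 3. A lift with $t>0$ requires a cut with $Z\subset Z(s)$. By Lemma 2.1(1), this forces $\theta(s)=\theta$ and $\kappa=\kappa(s)$.

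- If $\theta(s)<\theta$, the only lift has $t=0$, and it lies in $U'$.
- If $\theta(s)=\theta$, the lifts with $\alpha'\le\varphi$ are given by the integers $0\le t\le t_0$, where
$$t_0=\min\big(\{\varphi(v)-\alpha(v):v\in Z\}\cup\{u_h:h\in\partial Z\}\big)>0.$$
For $t<t_0$ the cut $\kappa(s')$ is unchanged. For $t=t_0$, either the vanishing set shrinks or some $m_h$ increases. So exactly the lift with $t=t_0$ lies in $U'$.

This completes the induction. At $j=N$ the vanishing sets are empty, so $\alpha^{(N)}=\varphi$. ∎

Call a frame *standard* if each $Z_i$ contains the preimage of $Z_i^0$ and all multiplicities equal $1$. For a standard frame put
$$\mathfrak S_\Lambda=\mathbb V\Big(\bigoplus_iL_i\otimes\mathcal I_{C_{Z_i}}\Big)\ \text{ over }\mathfrak B_\Gamma,\qquad[\mathfrak S_\Lambda]^{\rm vir}=\nu^![\mathcal A_\Gamma].$$

Let $\mathcal L_0\subset\mathcal L_{\Gamma_0}$ be the reduced closed substack where each $\varphi_i$ is positive on all vertices over $Z_i^0$. Put
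$$\widetilde{\mathcal L}_0=\mathcal L_0\times_{\mathcal L}\widetilde{\mathcal L},\qquad \widetilde{\mathfrak N}_0=\mathfrak N\times_{\mathcal L}\widetilde{\mathcal L}_0 .$$

**Theorem 5.2.** *Every $a\in A_*(\mathcal L_0)$ is the pushforward of a class $\tilde a\in A_*(\widetilde{\mathcal L}_0)$. The map $\tilde\rho:\widetilde{\mathfrak N}_0\to\mathfrak S_0$ is proper, and the flat pullback of $\tilde a$ satisfies*
$$\tilde\rho_*\big(\tilde a|_{\widetilde{\mathfrak N}_0}\big)=\sum_{\Lambda\ \rm standard}\rho_{\Lambda*}\big(P_\Lambda\cap[\mathfrak S_\Lambda]^{\rm vir}\big),\qquad P_\Lambda\in\mathsf R_\Gamma.\tag{5.1}$$

*Proof.* The map $\widetilde{\mathcal L}_0\to\mathcal L_0$ is proper, representable and surjective, so it is surjective on rational Chow groups. Indeed, excision reduces this to a single stratum, and approximation then reduces it to algebraic spaces.

Let $\Lambda_*$ be the frame on $\Gamma_0$ with all cuts empty. Up to nilpotents, $\widetilde{\mathcal L}_0$ is the open part of $(\mathcal T_N)_{\Lambda_*}$ over $\widetilde{\mathcal L}$, and $\widetilde{\mathfrak N}_0=(U_N)_{\Lambda_*}$. So $\tilde\rho$ is proper. Extending $\tilde a$ to $(\mathcal T_N)_{\Lambda_*}$ shows that the left side of (5.1) lies in $\mathsf T(U_N)$. By Proposition 4.2, it lies in $\mathsf T(U_0)$.

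At the initial stage $\alpha=0$. So $\mathcal T_\Lambda$ is empty unless all $m_{i,h}\ge1$ and each $Z_i$ contains the preimage of $Z_i^0$. In that case $\mathcal T_\Lambda=\mathcal A_\Gamma$.

By excision, $A_*(\mathcal A_\Gamma)$ is spanned by pushforwards from the $\mathcal A_{\Gamma'}$ of monomials in the classes $c_1(\mathcal O(\ell_h))$. These classes pull back to $-\psi_h-\psi_{\bar h}$. Finally, (2.2) replaces every multiplicity by $1$ at the cost of an Euler class in $\mathsf R_{\Gamma'}$. ∎

## 6. Proofs of the main results

### 6.1. Setup

Let $\tau$ have contact orders $\mu_{l,i}\in\mathbb Z$ at its legs. Fix an ample bundle $\mathcal O_X(1)$. For a stable map $f:C\to X$ put
$$M_i=f^*\mathcal O(D_i),\qquad L_i=M_i\big(-\textstyle\sum_l\mu_{l,i}p_l\big),\qquad H=\omega_C\big(\sum_lp_l\big)\otimes f^*\mathcal O_X(3).$$
We may assume that $\mathscr M(X,\tau)\ne\emptyset$, so that $\deg L_i=0$. There are finitely many effective classes of bounded degree. So for suitable $d,b$ these data define a map to $\mathfrak B$, and all the types in $\mathcal L(X,\tau)$ give graphs of $\mathcal A$.

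Let $\Gamma_0$ be the graph of $\tau$, and let $Z_i^0=\{v:X_v\subset D_i\}$. Realizability has two consequences:

- The stratum of an edge lies in $D_i$ exactly when one of its ends is in $Z_i^0$.
- A leg $l$ at a vertex outside $Z_i^0$ has $\mu_{l,i}\ge0$, and $X_l\subset D_i$ exactly when $\mu_{l,i}>0$.

Over $\mathfrak B$, define $M_i=L_i(\sum_l\mu_{l,i}p_l)$. For a standard frame $\Lambda$, let $W_i$ be the union of $C_{Z_i}$ and the markings with $\mu_{l,i}>0$. Put
$$\mathfrak S_\Lambda^+=\mathbb V\Big(\bigoplus_iM_i\otimes\mathcal I_{W_i}\Big),\qquad[\mathfrak S^+_\Lambda]^{\rm vir}=\nu^![\mathcal A_\Gamma].$$
Define $\mathfrak S_0^+$ in the same way from $(\Gamma_0,Z_i^0)$.

Every marking with $\mu_{l,i}<0$ lies on $C_{Z_i}$. Hence $L_i\otimes\mathcal I_{C_{Z_i}}\subset M_i\otimes\mathcal I_{W_i}$. By (2.2), $[\mathfrak S_\Lambda]^{\rm vir}$ pushes forward to $[\mathfrak S_\Lambda^+]^{\rm vir}$ times an element of $\mathsf R_\Gamma$. So (5.1) gives an identity of the same form on $\mathfrak S_0^+$, with the classes $[\mathfrak S^+_\Lambda]^{\rm vir}$ on the right.

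Let $\Theta=[\mathbb A^1/\mathbb G_m]$. The divisors define a smooth strict map $X\to\Theta^k$ with relative tangent bundle $T_X(-\log D)$. Pulling back their equations gives a map
$$\epsilon:\overline M_\tau\to\mathfrak S_0^+.$$
Apart from $H$, a point of $\mathfrak S_0^+$ is a map $C\to\Theta^k$, and $\overline M_\tau$ is open in the stack of its lifts to $X$. These lifts have the perfect obstruction theory dual to $R\pi_*f^*T_X(-\log D)$. Forgetting $H$ is smooth, and our formula for $H$ gives a section over $\overline M_\tau$. We define $\epsilon^!$ as the virtual pullback followed by Gysin pullback along this section.

### 6.2. The absolute side

For a standard frame $\Lambda$, we claim that
$$\overline M_\tau\times_{\mathfrak S_0^+}\mathfrak S_\Lambda^+=\bigsqcup_\Phi\overline M_\Phi,\qquad\epsilon^![\mathfrak S^+_\Lambda]^{\rm vir}=\sum_\Phi[\overline M_\Phi]^{\rm vir}.\tag{6.1}$$
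To describe the index set, let $I_x$ be the set of $i$ for which the piece, node or marking $x$ lies in $W_i$. Then $\Phi$ runs over the degenerations of $\tau$ with graph $\Gamma$ and the prescribed multidegrees in which $X_x$ is a component of $\bigcap_{i\in I_x}D_i$.

To prove (6.1), form the fibre product (1.2) from derived mapping stacks of prestable curves, once for the strata of $X$ and once for those of $\Theta^k$. For $X$, its stable locus carries the classes $[\overline M_\Phi]^{\rm vir}$ [STV]. For $\Theta^k$, it is the derived stack of line bundles $M_i$ with sections of $M_i\otimes\mathcal I_{W_i}$. This follows from the exact sequence
$$0\to M_i\otimes\mathcal I_{W_i}\to\bigoplus_{v\notin Z_i}M_i|_{C_v}\ \oplus\bigoplus_{\substack{x\text{ edge or leg}\\ i\notin I_x}}M_i|_x\to\bigoplus_{v(h)\notin Z_i}M_i|_{p_h}\to0 .$$

The strata of $X$ are pulled back from those of $\Theta^k$ along a smooth map, and fibre products commute with each other. So the first derived stack is the derived stack of lifts of $C\to\Theta^k$ to $X$ over the second. Its relative tangent complex is $R\pi_*f^*T_X(-\log D)$. Functoriality of virtual pullback [Ma] gives (6.1).

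### 6.3. The punctured side

We use the following description from [ACGS, §§2.5, 3.5, 4]; see also [BNR, §1].

- A prestable punctured map to $\Theta^k$ is a log curve with $k$ piecewise linear functions $\varphi_i$ that have integer slopes, are nonnegative at vertices, and have slopes $\mu_{l,i}$ on the legs.
- The puncturing condition says that $\chi^{\varphi_i(v)}=0$ whenever $v$ carries a leg with $\mu_{l,i}<0$. The basic monoid does not depend on the slopes of the legs.
- For realizable $\tau$, the stack of $\tau$-marked basic maps is reduced and pure-dimensional. The class $[\mathscr M(X,\tau)]^{\rm vir}$ is the virtual pullback of its fundamental class, for the obstruction theory above.

Using $\Theta^k$ in place of the Artin fan of $X$ changes these stacks only by an étale map.

Setting the slopes on the legs to zero replaces $M_i$ by $L_i$. Let $\mathcal L_\tau\subset\mathcal L_0$ be the open and closed substack where the slopes on the edges of $\Gamma_0$ are those of $\tau$. The puncturing condition holds automatically on $\mathcal L_\tau$, because a leg with $\mu_{l,i}<0$ lies over $Z_i^0$.

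Thus $\mathfrak N_\tau=\mathfrak N\times_{\mathcal L}\mathcal L_\tau$ is the stack of $\tau$-marked basic punctured maps to $\Theta^k$ that satisfy our degree bounds and are equipped with $H$. Since $X\to\Theta^k$ is strict,
$$\mathscr M(X,\tau)=\overline M_\tau\times_{\mathfrak S_0^+}\mathfrak N_\tau.\tag{6.2}$$
The virtual pullback from $\mathcal L_\tau$ is flat pullback to $\mathfrak N_\tau$ followed by $\epsilon^!$.

### 6.4. Proof of Theorem A

First suppose that $c$ is the virtual pullback of a class $a\in A_*(\mathcal L_\tau)$. This includes the virtual class, for which $a=[\mathcal L_\tau]$. Choose $\tilde a$ over $\mathcal L_\tau$ as in Theorem 5.2. Push (5.1) forward to $\mathfrak S_0^+$ and apply $\epsilon^!$, which commutes with proper pushforward.

By (6.2), and because $\tilde a$ pushes forward to $a$, the left side becomes $\rho_*c$. By (6.1), the right side becomes a sum of classes $\xi_{\Phi*}(P_\Phi\cap[\overline M_\Phi]^{\rm vir})$ with $P_\Phi\in\mathsf R_\Gamma$. Since $L_i$ and $M_i$ differ by markings, $P_\Phi$ is a polynomial in the classes listed in the theorem.

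Now let $c$ be any tropical class. For each type $\tau'\to\tau$ there is a finite map $\mathcal L(X,\tau')\to\mathcal L(X,\tau)$ onto the closure of the corresponding point. The étale map $\mathcal L(X,\tau')\to\mathcal L_{\tau'}$ identifies the dense open points, since both are the classifying stack of the torus of the cone $\tau'$. So classes pulled back from $\mathcal L_{\tau'}$ span the Chow group of that open point.

By excision and induction on the points, the pushforwards of such classes span $A_*(\mathcal L(X,\tau))$. Apply the first case to each $\tau'$, and push forward along $\overline M_{\tau'}\to\overline M_\tau$. A degeneration of $\tau'$ is a degeneration of $\tau$, so this gives (1.3). ∎

### 6.5. Proof of Corollary B

We use Johnston's birational invariance theorem [J1, Theorem 1.1], in the form recalled in [J2, Theorem 3.2 and the proof of Theorem 1.1]. It states that $\mathrm{st}$ is the base change of a proper DM type morphism of idealized Artin fans
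$$q:\mathcal A_{\gamma\to\tau}\to\mathcal L(X,\tau),$$
and that $[\mathscr M(\widetilde X,\gamma)]^{\rm vir}$ is the virtual pullback of $[\mathcal A_{\gamma\to\tau}]$.

Hence $\mathrm{st}_*(P\cap[\mathscr M(\widetilde X,\gamma)]^{\rm vir})$ is the virtual pullback of $q_*(P\cap[\mathcal A_{\gamma\to\tau}])$. It is therefore a tropical class.

The difference $\psi_l-\mathrm{st}^*\psi_l$ is the class of a piecewise linear function: the total length of the chain of edges that stabilization absorbs into the leg $l$. Expand the descendants, absorb these functions into $P$, and apply the projection formula and Theorem A. ∎

### 6.6. Proof of Corollary C

The evaluation maps, the classes $\psi_l$ and the map to $\overline M_{g,n}$ all come from $\overline M_\tau$. So we may insert them into (1.3).

In cohomology, the Gysin pullback in (1.2) has a Künneth decomposition determined by the classical topology of the strata. Each term therefore becomes a sum of products of absolute descendant classes of strata, with insertions $\mathrm{ch}_j(R\pi_*f^*\mathcal O(D_i))$.

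The Grothendieck–Riemann–Roch formula of Coates and Givental [CG] removes these insertions one at a time. It writes each one, capped with the virtual class, in terms of descendant classes with at most one extra marking and classes glued along one node. This proves the first assertion.

For the second assertion, stable vertices contribute tautological classes by hypothesis, and unstable vertices contribute numbers. These contributions are combined by gluing and forgetful pushforwards, which preserve tautological classes. ∎
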